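# Superfluidity at unit filling in a one-dimensional optical lattice of arbitrary depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bosons with contact repulsion in a one-dimensional optical lattice are studied in the continuum, with all Bloch bands and all tunnelings retained. Each lattice depth determines two parameters: the curvature $D$ of the lowest band and the interaction energy $U$ of its lowest Bloch state. It is proved that the insulating gap at unit filling vanishes whenever $U/D$ is below a positive constant that does not depend on the depth. In this regime the compressibility and the superfluid stiffness are strictly positive. The critical tunneling is therefore bounded uniformly, from the shallowest lattices to the tight-binding limit.

## I. Introduction

At zero temperature, bosons in a periodic potential pass from a superfluid to a Mott insulator as repulsion overcomes tunneling [1]. Optical lattices made this transition observable [2]. In one dimension it is expected at every depth, because even a weak commensurate potential pins a strongly repulsive gas [3]. For shallow lattices, however, the Bose-Hubbard (BH) description becomes doubtful. Sowiński [4] added next-nearest-neighbor tunneling to it, diagonalized rings of up to twelve sites, and found that the insulating lobe grows as the lattice gets shallower. Continuum Monte Carlo simulations [5,6] later removed the single-band approximation. They locate the transition by combining finite-size data with Luttinger-liquid theory.

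These determinations presuppose that the gap closes at a nonzero repulsion. Finite systems cannot distinguish a zero gap from a very small one, and to our knowledge no proof has been published. Rigorous results cover the insulating phase of lattice models [7] and the transition of hard-core lattice bosons in three dimensions [8]. The closest results are delocalization theorems for integer height functions [9–11]. They need nearest-neighbor weights of special forms, which the world lines of a continuum gas do not have.

Here the existence of the superfluid phase is proved for the untruncated Hamiltonian, with one threshold for all depths. The world lines are reduced exactly to an integer flow with rare defects, and the fluctuations of this flow are bounded from below by an uncertainty relation. The argument borrows the splitting of a transition kernel [12], auxiliary-variable couplings [13], the Fourier duality between decoding and uniformity [14], and hierarchical error correction [15].

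Section II introduces the model and the single-particle estimates. Section III contains the result and its proof, and Sec. IV the conclusions.

## II. The Model

We measure lengths in lattice periods and put $\hbar^2/2m=1$. On a ring of $L$ periods,

$$H=\int dx\,\Psi^\dagger\big(-\partial_x^2+V\sin^2\pi x-e_0-\mu\big)\Psi+\frac g2\int dx\,\Psi^{\dagger2}\Psi^2,\tag{1}$$

where $e_0$ is the bottom of the lowest band. Let $E(N,L)$ be the $N$-particle ground-state energy at $\mu=0$. As in [4], put

$$\mu_+=E(L+1,L)-E(L,L),\qquad \mu_-=E(L,L)-E(L-1,L).$$

The insulating gap is $\Gamma=\lim_{L\to\infty}(\mu_+-\mu_-)$.

Let $\varphi>0$ be the lowest Bloch function, with $\int_0^1\varphi^2=1$, and define

$$D=\Big(\int_0^1\varphi^{-2}dx\Big)^{-1}\le1,\qquad U=g\int_0^1\varphi^4dx.\tag{2}$$

The band starts as $e_0+Dq^2$. In terms of the tunnelings to successive neighbors, $D=t+4t'+9t''+\dots$. In a deep lattice $D$ and $U$ become the BH parameters, while for $V\to0$ they tend to $1$ and $g$.

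In the proofs we measure energies in units of $D$ and substitute $\psi=\Psi/\varphi$ and $y=D\int_0^x\varphi^{-2}$. Then $H=\mathcal K+\mathcal I-\mu N$, with

$$\mathcal K=\int\partial\psi^\dagger\partial\psi\,dy,\qquad \mathcal I=\tfrac12\int\psi^{\dagger2}\psi^2du,\qquad N=\int\psi^\dagger\psi\,dm.\tag{3}$$

Here $dm=\varphi^2dx$ and $du=(g/D)\varphi^4dx$. Every period has $y$-length $1$, $m$-mass $1$ and $u$-mass $\varepsilon=U/D$. A subscript on $\mathcal K,\mathcal I,N$ restricts the integral. The letters $c,C$ denote absolute positive constants.

Let $p_t$ be the one-particle heat kernel of $\mathcal K$ with respect to $m$, and $p_t^J$ its Dirichlet version on an interval $J$. In the Feynman-Kac formula a pair of paths carries the factor $e^{-\mathcal C}$, where $\mathcal C=g\int\delta(x-x')\,dt$ in the original units.

**Lemma 1.** The following bounds hold uniformly in $V$.

(a) $du\le C_0\varepsilon\,dm$.

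(b) $p_t\le4/\sqrt t$ for $1\le t\le L^2$.

(c) Fix $\delta\in(0,1)$ and let $\ell$ be a large integer. Let $J$ consist of $10\ell$ periods, let $I$ be its middle $8\ell$ periods, and put $\tau=\delta\ell^2$. Then $p^J_\tau\ge c/\ell$ on $I\times I$. A bridge of duration $\tau$ between points of $I$, conditioned to stay in $J$, has $\mathbb E\,\mathcal C\le C\varepsilon\ell$ against any given path. These constants depend only on $\delta$.

*Proof.* (a) Work in the original units, with one-particle kernel $k_t$ on the line, and put $b=\max\{1,(2\pi^2V)^{1/4}\}$. Shift the Feynman-Kac path by a linear ramp that reaches $\pm a$ during the last $s=\min(t,b^{-2})$ units of time. The second difference of the action is at most $a^2/2s+2\pi^2Va^2s/3\le a^2/s$. The Cauchy-Schwarz inequality then gives

$$k_t(x,z+a)\,k_t(x,z-a)\ge k_t(x,z)^2e^{-a^2/s}.$$

The same holds for $\varphi=\int\varphi(x)k_t(x,\cdot)\,dx$. Integrating over $a$, we find for $\varphi^2$ and for the probability density $P_t(x,z)=\varphi(z)k_t(x,z)/\varphi(x)$ that

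$$\varphi^2\le Cb,\qquad P_t\le C(t^{-1/2}+b).\tag{4}$$

A Gaussian trial function gives $e_0\le Cb^2$. Hence half of the mass of $\varphi^2$ lies within $C/b$ of the potential minimum, and $\int_0^1\varphi^4\ge cb$. Thus $gb\le CU$, which proves (a).

(b) The function $f=p_t(y,\cdot)$ satisfies $\int f\,dm\le1$ and, by the spectral theorem, $\int f'^2\le f(y)/t$. On $r=\lceil\sqrt t\,\rceil$ periods around $y$ its minimum is at most $1/r$. So $f(y)\le1/r+\sqrt{rf(y)/t}$, which gives the diagonal bound. The off-diagonal bound follows by Cauchy-Schwarz.

(c) Rescale $J$ to $[0,10]$. As a form on $H^1_0$, the rescaled $m$ differs from Lebesgue measure by $O(1/\ell)$. The Green operators therefore converge in norm, uniformly in $V$. Point evaluation is bounded on $H_0^1$, so $\ell p^J_\tau$ converges uniformly to the Brownian Dirichlet kernel, which is positive.

By this and (b), during the first half of its life the bridge has density at most $CP_t$. The second half is symmetric. Use (4) for $Dt\le1$, and $P_t\le Cb/\sqrt{Dt}$ for $Dt\ge1$. The result is $\mathbb E\,\mathcal C\le Cgb\sqrt\tau/D\le C\varepsilon\ell$. ∎

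## III. Method and Results

Let $W$ be the winding number of the world lines in the grand-canonical state at inverse temperature $\beta$. The compressibility is $\kappa=\beta\operatorname{Var}N/L$ and the superfluid stiffness is $\Upsilon=L\langle W^2\rangle/\beta$ [16].

**Theorem.** There are absolute constants $\varepsilon_0,\alpha>0$ with the following property. Let $V\ge0$, $g>0$ and $U^2/(\varepsilon_0D)\le\mu_0\le\varepsilon_0D$. Along a sequence $L\to\infty$, with $\beta/L$ fixed and of order $(D\mu_0)^{-1/2}$,

$$\min\{\operatorname{Var}N,\ \langle W^2\rangle\}\ge(D\mu_0/U^2)^\alpha\qquad\text{for all }\mu\in[\mu_0,2\mu_0].$$

**Corollary.** There is an absolute constant $\varepsilon_1>0$ such that, at every depth,

$$U\le\varepsilon_1D\quad\Longrightarrow\quad\Gamma=0 .$$

More generally, the zero-temperature density has no plateau at any filling $\rho$ between $U/(\varepsilon_1D)$ and $\varepsilon_1D/U$. At the corresponding chemical potential, the bounds of the Theorem hold with $\mu_0$ of order $U\rho$.

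To fix the scales, let $\ell$ be the power of two with $64\le\mu_0\ell^2<256$, in units of $D$. The number of atoms in this healing length is of order $\Lambda=1/(\varepsilon\ell)$, and $\Lambda^2$ is of order $D\mu_0/U^2$. Both $\ell$ and $\Lambda$ are large when $\varepsilon_0$ is small.

Divide the ring into $10M_x$ *blocks* of length $\ell$. Divide imaginary time into $M=AM_x$ *slabs* of duration $\tau=\delta\ell^2$. The absolute constants $\delta$ and $A\in4\mathbb N$ are fixed in Lemma 3, and $M_x\to\infty$.

A random set $X$ is called *rare* if $\mathbb P(S\subset X)\le\Lambda^{-a|S|}$ for all $S$ and all large $\Lambda$, with an absolute $a>0$. Finite unions and bounded neighborhoods of rare sets are rare. Indeed, containing $S$ forces one of at most $C^{|S|}$ sets, of size at least $|S|/C$, to lie in one of the original sets. Events of probability at most $\Lambda^{-a}$ that are conditionally independent beyond a bounded distance also form a rare set.

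### A. Densities and displacements

**Lemma 2.** Let $E_0$ be the lowest eigenvalue of $H$ in Fock space, and let $S$ be a union of $j$ blocks. Then

$$H-E_0\ge\tfrac18\mathcal K_S+\ell^{-2}\int_S\psi^\dagger\psi\,(dy+dm)-Cj\Lambda/\ell^2,\tag{5}$$

$$H-E_0+\mu N_S\ge cj\Lambda/\ell^2.\tag{6}$$

*Proof.* On an interval of $h$ periods, any two-particle function obeys

$$|f(y_1,y_2)|^2\le4|f(y,y)|^2+4h\!\int\!|\partial_2f(y,z)|^2dz+2h\!\int\!|\partial_1f(z,y_2)|^2dz.$$

Integrate against $dm(y_1)\,dm(y_2)\,du(y)$, use Lemma 1(a), and sum over pairs. On this interval we get $N(N-1)/2\le(4h/\varepsilon)\mathcal I+4C_0h^2(N-1)\mathcal K$, and hence

$$N\le1+(\varepsilon h)^{-1}+8C_0h^2(\mathcal K+\mathcal I).$$

Also $\int\psi^\dagger\psi\,dy\le2N+2h^2\mathcal K$. Cutting a block $I$ into a fixed large number of such intervals gives, for any constant $B$,

$$B\ell^{-2}\int_I\psi^\dagger\psi\,(dy+dm)\le\tfrac14(\mathcal K_I+\mathcal I_I)+C_B\Lambda/\ell^2.\tag{7}$$

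Now remove particles from an arbitrary state with probability $\chi(y)=\frac12e^{-\operatorname{dist}(y,S)/\ell}$. In normal-ordered operators this replaces $\psi$ by $\sqrt{1-\chi}\,\psi$. The resulting state has energy at least $E_0$. Since $|\chi'|\le\chi/\ell$, it follows that

$$H-E_0\ge\int\chi\Big[\tfrac12\partial\psi^\dagger\partial\psi\,dy+\tfrac12\psi^{\dagger2}\psi^2du-\psi^\dagger\psi\,(\ell^{-2}dy+\mu\,dm)\Big].$$

On each block $\chi$ varies by at most a factor $e$, and $\int\chi\,dy\le Cj\ell$. Applying (7) block by block proves (5).

For (6), replace $\psi$ by $\psi+e^{i\vartheta}f$, with $f$ real, and average over $\vartheta$:

$$H-E_0+2\int f^2\psi^\dagger\psi\,du\ge\mu\int f^2dm-\int f'^2dy-\tfrac12\int f^4du.$$

Take $f$ to be a tent of height $(\mu/2C_0\varepsilon)^{1/2}$ on each block of $S$. The integral on the left is then at most $\mu N_S$. Because $\mu\ell^2\ge64$, the right side is at least $cj\mu^2\ell/\varepsilon$. ∎

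Taking $S$ to be the whole ring in (5), and using Lemma 1(b) for the resulting free-boson trace, we obtain

$$1\le Z(\beta'):=\operatorname{Tr}e^{-\beta'(H-E_0)}\le e^{C\Lambda L/\ell}\qquad(\beta'\ge\ell^2).\tag{8}$$

A *box* is a block observed during two consecutive slabs. Let $\bar N$ be its time-averaged particle number. Let $F$ be the number of trajectories that cross the block from end to end during this time. The box is *regular* if $c_1\Lambda\le\bar N\le C_1\Lambda$ and $F\le c_1\Lambda/4$.

**Lemma 3.** For suitable absolute constants $c_1,C_1,\delta,A$, the irregular boxes are rare.

*Proof.* Take $j$ simultaneous boxes, with blocks forming $S$. Insert a weight $\mathcal W$ in the Feynman-Kac formula for $e^{-2\tau(H-E_0)}$, and call the resulting operator $T$. With $\lambda=\log\cosh\frac18$, we claim the following bounds.

| Weight $\mathcal W$ | Bound on the norm of $T$ |
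|---|---|
| $\exp(2\delta\sum\bar N)$ | $e^{C\delta\Lambda j}$ |
| $\exp(-2\tau\mu\sum\bar N)$ | $e^{-c\delta\Lambda j}$ |
| $\exp(\frac\lambda4\sum F)$ | $e^{C\delta\Lambda j}$ |

The first two follow at once from (5) and (6).

For the third, consider the stationary reversible diffusion $Y$ associated with the $N$-particle ground state, of energy $E_N\ge E_0$. Let $G'=\ell^{-1}\mathbf 1_S$, with trajectories lifted to the line. The Lyons-Zheng decomposition [17] writes the increments of $G(Y_i)$ as the average of those of a forward and a backward martingale. In each time direction the martingales of different particles are orthogonal. Their brackets sum to $Q$, where $Q/2$ is the time integral of the potential $\ell^{-2}\int_S\psi^\dagger\psi\,dy$.

Let $n_i$ and $\hat n_i$ count the successive displacements by $1/8$ of the two martingales. A martingale with $n$ such displacements oscillates by at most $(n+2)/8$. A trajectory that crosses $j_i$ blocks of $S$ changes $G$ by at least $j_i$, so $n_i+\hat n_i\ge j_i$.

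Restart the exponential martingale $\cosh(\cdot)\,e^{-\langle\cdot\rangle/2}$ after each displacement, and multiply over particles. This shows that $\mathcal Z=e^{\lambda\sum n_i-Q/2}$ has mean at most one given $Y(0)$. The same holds for its backward analogue $\hat{\mathcal Z}$ given $Y(2\tau)$. Since $\mathcal W\le(\mathcal Z\hat{\mathcal Z})^{1/4}e^{Q/4}$, Hölder's inequality gives, for normalized symmetric $\Phi,\Phi'\ge0$,

$$\mathbb E\big[\Phi(Y(0))\,\mathcal W\,\Phi'(Y(2\tau))\big]\le\mathbb E\big[\Phi\,e^{Q/2}\,\Phi'\big]^{1/2}\le e^{\tau(E_N-E_0)+C\delta\Lambda j}.$$

The last step uses (5). Multiplying by $e^{-2\tau(E_N-E_0)}$ proves the third bound.

Choose $C_1$ large, $c_1$ small, and then $\delta$ small. If all $j$ boxes violate the same condition, the corresponding $\mathcal W$ exceeds its norm bound by a factor $e^{c\delta\Lambda j}$.

Finally, consider boxes whose starting slabs are congruent modulo four. Apply Hölder's inequality for traces to the $M/4$ groups of four slabs. Relative to $Z(\beta)^{4/M}$, a group containing a weight contributes at most

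$$\|T\|\,Z(\beta/2)^{4/M}\le\|T\|\,e^{C\Lambda/A},$$

by (8). The other groups contribute one. For large $A$, any $j$ such boxes therefore violate a given condition with probability at most $e^{-c\delta\Lambda j}$. The irregular boxes are a union of twelve such rare sets. ∎

### B. Reduction to an integer flow

In the Feynman-Kac representation, the points on each slice between slabs have reference measure $m^{\otimes N}/N!$. Within a slab they are matched in all possible ways by *lines*. A line from $x$ to $x'$ has weight $e^{\mu\tau}$ times the bridge measure of mass $p_\tau(x,x')$. Each pair of lines has weight $e^{-\mathcal C}$.

Tile each slab by cells of ten blocks, displaced by five blocks from one slab to the next. These cells are the vertices $v$ of a tilted square lattice on a torus. Write $J_v$ for the cell and $I_v$ for its middle eight blocks. Overlapping cells in consecutive slabs are joined by an edge $e$, directed forward in time. The associated interval $I_e=I_v\cap I_{v'}$ has three blocks.

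Suppose that all boxes near $v$ are regular. A line meeting $J_v$ either stays within one block of it or crosses a flanking block. Hence at most $C\Lambda$ lines meet $J_v$. Also, at least $c_1\Lambda$ trajectories visit the middle block of an adjacent $I_e$. At least $c_1\Lambda/2$ of them stay in $I_e$ throughout both slabs.

We now add auxiliary randomness and condition in three steps. None of these changes the law of the world lines. Put $\theta=\Lambda^{-1/4}$ and $n=\lfloor\Lambda^{1/8}\rfloor$.

**Step 1: active lines.** A line that stays in $J_v$ and has both ends in $I_v$ is declared *light* with probability $\theta$. Condition on all other lines. Including its interaction with them, a light line from $x$ to $x'$ has weight $b_v(x,x')\,Q^v_{xx'}$, where $Q^v_{xx'}$ is a probability law and $b_v$ is its normalization.

Let $a_v=\inf_{I_v\times I_v}b_v$. Declare a light line *active* with probability $a_v/b_v(x,x')$, and condition on all inactive lines. An active line then has weight $a_vQ^v_{xx'}$. Its total mass no longer depends on its ends.

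If the boxes near $v$ are regular, Lemma 1 and Jensen's inequality give $c\theta/\ell\le b_v\le C\theta/\ell$. They also show that $Q^v_{xx'}$ is at most $C$ times the free confined bridge law. Therefore

$$a_v/b_v\ge c,\qquad \mathbb E_{Q^v}\,\mathcal C\le C/\Lambda\quad\text{against any path}.\tag{9}$$

**Step 2: integer variables.** The only slice points not yet fixed are those joining two active lines. Let $k_e$ be their number in $I_e$. Order them at random, append an infinite sequence of independent points with law $m|_{I_e}/3\ell$, and condition on the resulting lists.

Let $n_v$ be the number of active lines in $v$. It equals a known constant plus the sum of $k_e$ over the two incoming edges. It also equals another known constant plus the sum over the two outgoing edges. So $k$ is an integer flow with prescribed divergence. Its weight is $\prod_vw_v(k)$, where

$$w_v(k)=a_v^{n_v}\,n_v!\;\mathcal R_v(k)\prod_{e\text{ leaving }v}\frac{(3\ell)^{k_e}}{k_e!}.\tag{10}$$

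Here $\mathcal R_v$ is the mean Boltzmann factor of the interactions among the light lines of $v$. The mean is taken over a uniform matching of the active ends and over independent lines with laws $Q^v$. Light lines in different cells do not interact.

Up to known constants, $N$ is the flux of $k$ through a time slice. Likewise $W$ is its flux across a fixed point of the ring, which we take at a cell boundary.

Call $v$ *good* if the boxes near it are regular, it has at most $C\theta\Lambda$ light lines, and $k_e\ge c\theta^2\Lambda$ on its four edges. Given the world lines, the labels can be generated by independent uniform variables attached to the lines. By (9) and Chebyshev's inequality, the last two conditions fail in a regular neighborhood with probability at most $C/(\theta^2\Lambda)$. These failures are contained in events of finite range. Thus the vertices that are not good are rare.

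At a good vertex, adding one initial and one final point changes $\mathcal R_v$ by a factor $1+O(\theta)$. To see this, couple the two uniform matchings: either join the two new points, or replace a random line by two lines ending at them. Let $\mathcal R^\circ$ be the mean Boltzmann factor of the lines common to both matchings. Both values of $\mathcal R_v$ are at most $\mathcal R^\circ$. Given the common lines, each of the at most two remaining lines interacts with at most $C\theta\Lambda$ others. By (9) and $e^{-x}\ge1-x$, both values are at least $(1-C\theta)\mathcal R^\circ$. The estimate remains valid after $O(n)$ such changes.

**Step 3: exact local weights.** Draw independent $\xi_e\in\{0,\dots,n\}$ with probabilities proportional to $\binom n{\xi_e}^2$, and reveal $z_e=k_e-\xi_e$. The admissible values at $v$ now form the *window* $0\le k_e-z_e\le n$, subject to the divergence constraint.

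Let $n_v^0$ be $n_v$ with the incoming $k_e$ replaced by $z_e$. Let $\hat w_v$ be the largest multiple of

$$(a_vn_v^0)^{n_v}\prod_{e\text{ leaving }v}(3\ell/z_e)^{k_e}$$

that is at most $w_v$ throughout the window. Put $\hat w_v=0$ if some adjacent $z_e\le0$.

Any two points of the window are joined by at most $6n$ additions or removals of a pair of ends. At a good vertex, the factorials in (10) differ from exponentials by a factor $1+O(n^2/\theta^2\Lambda)$. Consequently

$$\hat w_v/w_v\ge1-Cn\theta-Cn^2/(\theta^2\Lambda)\ge1-C\Lambda^{-1/8}.$$

Declare $v$ *open* with probability $\hat w_v(k)/w_v(k)$, independently. Reveal which vertices are open. Reveal also $k_e$ on all edges touching the other vertices, and call these edges *frozen*. The frozen edges are rare.

Let $\mathcal F$ denote everything revealed so far. Given $\mathcal F$, the flow has exactly the law

$$\pi(k)\propto\prod_{e\text{ not frozen}}\binom n{k_e-z_e}^2\lambda_e^{k_e},\tag{11}$$

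with prescribed divergence and prescribed frozen values. The numbers $\lambda_e>0$ are determined by $\mathcal F$.

### C. Dual angles and their decoding

For a divergence-free integer flow $j$, let $T_j$ be the shift $k\mapsto k+2j$. It acts unitarily on square-summable functions of flows with the prescribed divergence. Put $\Omega=\sqrt\pi$. If $k\pm j$ both lie in the support of $\pi$, so does $k$. The factors $\lambda_e$ cancel at this midpoint, and we obtain

$$\langle\Omega,T_j\Omega\rangle=\sum_k\sqrt{\pi(k+j)\pi(k-j)}=\sum_k\pi(k)\prod_e\gamma_e(j_e).$$

On a frozen edge $\gamma_e(j)=\mathbf 1_{j=0}$. On any other edge, with $\xi=k_e-z_e$,

$$\gamma_e(j)=\frac{\xi!^2}{(\xi+j)!\,(\xi-j)!}\cdot\frac{(n-\xi)!^2}{(n-\xi+j)!\,(n-\xi-j)!}.$$

The ratio $r!^2/[(r+j)!(r-j)!]$ is the $j$th Fourier coefficient of the probability density proportional to $\cos^{2r}\pi\eta$ on $[-\frac12,\frac12]$. Hence

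$$\langle\Omega,T_j\Omega\rangle=\mathbb E\big[e^{2\pi i\langle\eta,j\rangle}\,\big|\,\mathcal F\big],\tag{12}$$

where, given $\mathcal F$ and $k$, the angles $\eta_e\in[-\frac12,\frac12]$ are independent and symmetric. They are uniform on frozen edges. They have variance at most $C/n$ on the other edges whenever $n/4\le\xi_e\le3n/4$.

The $\xi_e$ were drawn independently, and each misses this range with probability at most $C/n$. So the set where $|\eta_e|>\Lambda^{-1/32}$ is rare. For $\sigma=\Lambda^{-a}$, with a small absolute $a$, we conclude that

$$\mathbb P\big(|\eta_e|>\sigma\text{ for all }e\in S\big)\le\sigma^{|S|}\qquad\text{for every }S.\tag{13}$$

Moreover, given the moduli $|\eta|$, the signs are independent and fair.

Let $q_x$ be the circulation of $\eta$ around the face $x$. Let $s$ be a zigzag cycle winding once around the time direction, or once around the ring.

**Lemma 4.** For small $\sigma$ and large $L$, there is a function $\Theta$ of $q\bmod1$ such that

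$$\mathbb E\,\big|e^{2\pi i(\langle\eta,s\rangle-\Theta)}-1\big|^2\le C\sigma^{1/6}.$$

*Proof.* Let $Y\ge0$ depend on $\eta$ in some region. We say that $Y$ has *cost* at most $w$ if

$$\mathbb E\big[Y\,\big|\,|\eta|\big]\le\sum_Sw_S\,\mathbf 1\{|\eta_e|>\sigma\text{ on }S\},\qquad\sum_Sw_S\,\sigma^{|S|}\le w,$$

with $w_S\ge0$ and with $S$ running over subsets of that region. Then $\mathbb EY\le w$ by (13). Costs add, and they multiply for variables in disjoint regions. Distances below are maximum-norm distances on the square lattice of faces, and the faces carry a fixed order.

Put $r_0=(4\sigma)^{-1/40}$ and $r_{k+1}=r_k^{3/2}$. We construct functions $X^k$ of $q\bmod1$, together with decompositions

$$X^k=q+\nu^k+\sum_{j<k}\sum_xd^j_x,$$

having two properties.

1. The field $\nu^k$ is integer-valued. The values $X^k_x$ and $\nu_x^k$ are odd in $\eta$, depend only on $\eta$ within distance $r_k$ of $x$, and are bounded by $r_k^6$. The event $\nu^k_x\ne0$ has cost at most $r_k^{-40}$.
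2. Each $d_x^j$ is an integer-valued function with sum zero, bounded by $r_{j+1}^6$, and odd in $\eta$. Both its support and its dependence on $\eta$ lie within distance $r_{j+1}$ of $x$. The event $d^j_x\neq0$ has cost at most $r_{j+1}^2r_j^{-40}$.

Start with the representative $X^0$ of $q\bmod1$ in $[-\frac12,\frac12)$. Ties have probability zero. Since $\nu_x^0\ne0$ requires $|\eta_e|>\sigma$ on one of four edges, property 1 holds.

*A variance bound.* For a function $f$ on faces, let $\partial f$ be the flow given by its differences across edges. Suppose that $|\partial f|\le\gamma$, and that the $r_k$-neighborhood of the support of $\partial f$ has at most $C\gamma^{-2}$ faces. Put

$$\mathcal E(f)=\langle X^k-\nu^k,f\rangle=\langle\eta,\partial f\rangle+\sum_{j<k}\sum_x\langle d_x^j,f\rangle.$$

The square of the first term has cost at most $C\sigma$. By neutrality, $|\langle d_x^j,f\rangle|\le Cr_{j+1}^9\gamma$, and this term vanishes away from the support of $\partial f$. By oddness, terms more than $2r_{j+1}$ apart are uncorrelated given $|\eta|$. The square of the level-$j$ sum thus has cost at most $Cr_{j+1}^{22}r_j^{-40}=Cr_j^{-7}$. Using $(\sum_jS_j)^2\le\sum_j2^{j+1}S_j^2$, we find

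$$\operatorname{cost}\,\mathcal E(f)^2\le C\sigma^{1/6}.\tag{14}$$

*Reading the charges.* Put $R=r_{k+1}/200$. Around a face $x$, take all radii $b_i=10r_k4^{i-1}$ with $2b_i\le R$. Their number is $h\ge\frac14\log r_k$. Let $f_i$ equal one within distance $b_i$ of $x$, vanish beyond $2b_i$, and interpolate linearly.

Round each of the readings $\langle X^k,f_i\rangle=\langle\nu^k,f_i\rangle+\mathcal E(f_i)$ to an integer, with ties rounded toward zero. Let $\zeta_x$ be the value taken by more than half of them, or zero if there is none.

Call $x$ *misread* if $|\mathcal E(f_i)|\ge\frac12$ for at least $h/4$ indices. The $\mathcal E(f_i)$ depend on disjoint regions. By (14), misreading has cost at most $2^h(C\sigma^{1/6})^{h/4}\le r_k^{-100}$.

*Correcting them.* Subtract $\zeta_x$ from $X_x^k$ whenever $x$ is the first face with $\zeta\neq0$ within distance $3R$ of itself. This defines $X^{k+1}$. Make the same subtractions in $\nu^k$, and call the support of the result $\Sigma$.

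Consider the part of $\Sigma$ within $3R$ of a face $x\in\Sigma$. Remove it, and call the removed charges $d_x^k$, if three conditions hold: $x$ is its first face, its total charge is zero, and $\Sigma$ has no other face within $10R$ of $x$. The removed sets are disjoint. What remains is $\nu^{k+1}$.

Oddness and the ranges are immediate. The size bounds follow from $|\zeta_x|\le(2R+1)^2r_k^6+1$. A face of $\Sigma$ is either misread or within $R$ of the support of $\nu^k$. This gives the cost in property 2.

It remains to bound the cost of $\nu^{k+1}_x\ne0$. Suppose that, within $100R$ of $x$, no face is misread and the support of $\nu^k$ has diameter at most $2r_k$. If $x\in\Sigma$, this cluster comes within $R$ of $x$. Let $\zeta$ be its total charge.

The cluster meets at most one annulus around any center. So the nearby majority values are all $0$ or $\zeta$. They equal $\zeta$ on the cluster and vanish beyond distance $R$ from it. If $\zeta\neq0$, exactly one nearby subtraction is made, and otherwise none. The result is neutral and isolated, so it is removed, and $\nu^{k+1}_x=0$.

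Failure therefore requires a misread face, or two charged faces with disjoint regions of dependence. Its cost is at most

$$CR^2r_k^{-100}+CR^4r_k^{-80}\le r_{k+1}^{-40}.$$

This closes the induction.

*The winding cycle.* Stop at the last $k$ with $r_k\le M_x/100$. Then $\nu^k$ vanishes everywhere, except with probability at most $CM_x^2r_k^{-40}$, which tends to zero.

Let $\bar s$ be the translation-invariant real flow homologous to $s$. It satisfies $|\bar s|\le C/M_x$. Write $s-\bar s=\partial f$ and set $\Theta=\langle X^k,f\rangle$. When $\nu^k=0$,

$$\Theta-\langle\eta,s\rangle=-\langle\eta,\bar s\rangle+\sum_{j<k}\sum_x\langle d_x^j,f\rangle.$$

Since $s$ is an integer flow and $d_x^j$ is integer and neutral, we may replace $f$ in each term, modulo one, by a local primitive of $-\bar s$. The proof of (14) now applies with $\gamma=C/M_x$, and the lemma follows. ∎

### D. Fluctuations and the insulating gap

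*Proof of the Theorem.* By (12), the joint spectral measure of the commuting shifts $T_j$ in the state $\Omega$ is the conditional law of $e^{2\pi i\langle\eta,j\rangle}$. Evaluate $\Theta$ on the shifts around single faces. This gives an operator $\hat\Theta$ that commutes with $N$ and $W$.

Take $s$ in the time direction and put $\mathcal U=T_se^{-2\pi i\hat\Theta}$. This unitary raises $N$ by two, and Lemma 4 gives

$$\mathbb E\,\|\mathcal U\Omega-\Omega\|^2\le C\sigma^{1/6}.$$

With $\tilde N=N-\mathbb E[N|\mathcal F]$, we have

$$2=\langle\mathcal U\Omega-\Omega,\tilde N\mathcal U\Omega\rangle+\langle\tilde N\Omega,\mathcal U\Omega-\Omega\rangle\le2\,\|\mathcal U\Omega-\Omega\|\sqrt{\operatorname{Var}(N|\mathcal F)+4}.$$

Jensen's inequality now gives $\operatorname{Var}N\ge\mathbb E\operatorname{Var}(N|\mathcal F)\ge c\sigma^{-1/6}-4$. Taking $s$ around the ring gives the same bound for $W$. Since $\sigma$ is a fixed negative power of $\Lambda$, the Theorem follows. ∎

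*Proof of the Corollary.* Let $e(\rho)$ be the thermodynamic ground-state energy density, and $P(\mu)$ its Legendre transform. By (8), $(\beta L)^{-1}\log\operatorname{Tr}e^{-\beta H}$ converges to $P$ along our sequence. Its second derivative is $\kappa$, which the Theorem bounds from below uniformly on $[\mu_0,2\mu_0]$. So $P$ is strictly convex on the whole allowed range of $\mu$.

On that range, a uniform coherent state and (7) give $\mu^2/2U\le P(\mu)\le C\mu^2/U$. By convexity, the density is of order $\mu/U$. For small $\varepsilon_1$, every filling in the Corollary therefore corresponds to the interior of this range. Strict convexity of $P$ excludes a plateau there, so $e$ is differentiable at these fillings.

To pass to $\mu_\pm$, we show that $E(N,L)$ is convex in $N$, by an argument of Lieb-Mattis type [18]. Two independent copies of the gas form a gas of spin-$\frac12$ bosons with pair potential $\frac g2\delta(x_i-x_j)(1+\sigma_i^z\sigma_j^z)$. Coinciding bosons are in a triplet state, so this equals

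$$g\,\delta(x_i-x_j)\big[1-\tfrac12(\sigma_i^x\sigma_j^x+\sigma_i^y\sigma_j^y)\big].$$

Use the eigenbasis $\uparrow,\downarrow$ of $\sigma^x$, with phases chosen so that $\sigma^y$ is a real spin flip. The off-diagonal terms are then negative, and they conserve the parity of the number of $\downarrow$ spins. Hence the even sector of $2N$ particles has a nonnegative ground state.

The state $(a_\uparrow^{\dagger2}+a_\downarrow^{\dagger2})^N|0\rangle$, built on the constant orbital, is strictly positive in this sector and has $N$ particles in each copy. It overlaps the ground state, whose energy is thus at least $2E(N,L)$. The even sector also contains the symmetrized product of the ground states with $N+1$ and $N-1$ particles. Therefore

$$2E(N,L)\le E(N+1,L)+E(N-1,L).$$

This convexity gives, for every small $a>0$,

$$\frac{e(1)-e(1-a)}a\le\liminf\mu_-\le\limsup\mu_+\le\frac{e(1+a)-e(1)}a,$$

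together with $\mu_-\le\mu_+$. Letting $a\to0$ shows that both $\mu_\pm$ tend to $e'(1)$. Thus $\Gamma=0$. ∎

## IV. Conclusions

The continuum Bose gas at unit filling was shown to be gapless, compressible and superfluid for $U\le\varepsilon_1D$, at every lattice depth. At infinite repulsion the gas maps onto a filled band of free fermions [19], which is gapped for every $V>0$. The insulating lobe thus terminates at a strictly positive coupling, and its critical tunneling obeys $(D/U)_c\le1/\varepsilon_1$ uniformly in $V$.

The ratio $U/D$ is the appropriate variable at both ends. The numerical values quoted in [5] correspond to $U_c/D\approx7$ for $V\to0$ and $U_c/D\approx3.4$ in a deep lattice. A negative $t'$ lowers $D$, which agrees with the direction of the shift found in [4]. The truncation cannot be continued to very shallow lattices, however, since $t+4t'\to0$ as $V\to0$ while $D\to1$.

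The constants $\varepsilon_1$ and $\alpha$ produced by the proof are very small. The result therefore does not refine the Monte Carlo value of the critical point, and it does not address the insulating side at finite repulsion. It establishes the phase whose boundary those calculations measure, with no band truncation, finite-size extrapolation or field-theoretic assumption.
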